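\documentclass[12pt]{amsart}
\usepackage{amssymb,times}
\parskip=\medskipamount

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defn}{Definition}
\newtheorem{Remark}{Remark}

\newcommand{\mf}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\chf}[1]{\mathbf{1}_{#1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Brown measures for free L\'evy processes]{Brown measures for free L\'evy processes and unitarily invariant matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
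We prove that the Brown measures of the sum and of the product of two $\ast$-free operators depend continuously on their $\ast$-distributions, as long as neither operator is a scalar. No moments, not even logarithmic ones, are assumed. The same is true for random matrices: if $A_n$, $B_n$ are arbitrary matrices with non-scalar limits and $U_n$ is Haar unitary, the eigenvalue distributions of $A_n + U_n B_n U_n^\ast$ and $A_n U_n B_n U_n^\ast$ converge to these Brown measures. This gives convergence of the spectrum for the complex variations and stochastic exponentials of a general free L\'evy process, along both free and random matrix triangular arrays. For bounded matrices whose limits have no eigenvalues, the result extends to all non-commutative polynomials involving at least two variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $\set{X(t) : t \geqslant 0}$ be a free L\'evy process, that is, a stochastically continuous family of self-adjoint operators, affiliated to a tracial $W^\ast$-probability space $(\mc{A}, \tau)$, with $X(0) = 0$ and with free stationary increments. We say that probability measures $\mu_N$ on $\mf{R}$ are \emph{attracted} to this process if $\mu_N^{\boxplus N}$ converges weakly to the distribution of $X(1)$. We call a continuous function $p : \mf{R} \rightarrow \mf{C}$ \emph{admissible} if it vanishes at $0$ and is twice differentiable there. Anshelevich and Wang constructed the variations of the process by means of the following limit theorem.

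\begin{Thm}[Section 3 of \cite{AW}]
Let $\mu_N$ be attracted to $\set{X(t)}$, and for each $N$ let $\set{X_{i,N} : i \in \mf{N}}$ be free with distribution $\mu_N$. If $p$ is admissible and real-valued, then $\sum_{i=1}^{[Nt]} p(X_{i,N})$ converges in distribution to $X^p(t)$, where $\set{X^p(t)}$ is again a free L\'evy process.
\end{Thm}

The classical model for this result \cite{AT} also covers the joint behavior of several variations, and the elementary symmetric polynomials. The corresponding objects here are
\begin{equation}
\label{Eq:Sum-product}
S_N(t) = \sum_{i=1}^{[Nt]} p(X_{i,N}), \qquad \Pi_N(t) = \bigl(1 + p(X_{1,N})\bigr) \cdots \bigl(1 + p(X_{[Nt],N})\bigr)
\end{equation}
for complex-valued $p$. For $p(x) = x + i x^2$, the sum combines the process with its quadratic variation. For $p(x) = z x$, the product is the generating function of the ordered elementary symmetric polynomials, and approximates a stochastic exponential. These operators are typically not normal, and they have two different kinds of distribution.

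\begin{Defn}
Tuples $x_n$ of affiliated operators converge to a tuple $x$ \emph{in $\ast$-distribution} if $Q(x_n) \rightarrow Q(x)$ in distribution for each self-adjoint polynomial $Q$ in the variables and their adjoints.
\end{Defn}

This is joint convergence in distribution, in the sense of \cite{AW}, of the real and imaginary parts. The second kind of distribution describes the spectrum. It is usually defined when $\tau[\log^+ \abs{y}] < \infty$, but a renormalization allows us to do without this condition. Let $s_t(y)$, $0 < t < 1$, be the generalized singular values of $y$, that is, the decreasing quantile function of $\abs{y}$.

\begin{Defn}
For an affiliated operator $y$ and $z \in \mf{C}$, let
\[
h_y(z) = \int_0^1 \log \frac{s_t(y - z)}{1 + s_t(y)} \,dt \in [-\infty, \infty).
\]
If $h_y$ is locally integrable and $\beta_y = \frac{1}{2\pi} \nabla^2 h_y$ is a probability measure, we say that $y$ \emph{has Brown measure} $\beta_y$.
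\end{Defn}

If $\tau[\log^+ \abs{y}] < \infty$, then $h_y(z)$ differs from $\tau[\log \abs{y - z}]$ by a constant, so $\beta_y$ exists and is the measure of Brown \cite{Brown} and Haagerup--Schultz \cite{HS}. For a matrix it is the empirical distribution of the eigenvalues.

Convergence in $\ast$-distribution does not imply convergence of Brown measures. For example, nilpotent Jordan blocks converge to a Haar unitary. Our first main result says that this discontinuity disappears after any non-trivial free addition or multiplication. By a scalar we mean a multiple of the identity.

\begin{Thm}
\label{Thm:Free}
Let $a, b$ be $\ast$-free affiliated operators, neither of them a scalar. Then $a + b$ and $a b$ have Brown measures. If $a_n, b_n$ are $\ast$-free for each $n$, and $a_n \rightarrow a$, $b_n \rightarrow b$ in $\ast$-distribution, then
\[
\beta_{a_n + b_n} \rightarrow \beta_{a + b} \quad \text{and} \quad \beta_{a_n b_n} \rightarrow \beta_{a b}
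\]
weakly.
\end{Thm}

The second main result is the corresponding statement for random matrices. It extends Voiculescu's theorem on the spectrum of the sum of randomly rotated Hermitian matrices to arbitrary matrices.

\begin{Thm}
\label{Thm:Matrix}
Let $a, b$ be as in Theorem~\ref{Thm:Free}. Let $A_n, B_n$ be complex $n \times n$ matrices, possibly random, such that $A_n \rightarrow a$ and $B_n \rightarrow b$ in $\ast$-distribution, in probability. Let $U_n$ be a Haar unitary matrix independent of $(A_n, B_n)$. Then the empirical eigenvalue distributions of
\[
A_n + U_n B_n U_n^\ast \quad \text{and} \quad A_n U_n B_n U_n^\ast
\]
converge weakly in probability to $\beta_{a+b}$ and $\beta_{ab}$, respectively.
\end{Thm}

\begin{Remark}
Nothing is assumed about the norms, the small singular values, or the eigenvalues of $A_n$ and $B_n$. Their own eigenvalue distributions need not converge, or even be tight. The hypothesis that the limits are not scalars cannot be dropped from either theorem: take for $A_n$ a Jordan block, and $B_n = I_n$.
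\end{Remark}

We can now treat the operators \eqref{Eq:Sum-product} for a general free L\'evy process.

\begin{Thm}
\label{Thm:Levy}
Let $\mu_N$ be attracted to $\set{X(t)}$, let $p$ be admissible, and let $t > 0$. Suppose that either
\begin{enumerate}
\item
$\set{X_{i,N} : i \in \mf{N}}$ are free with distribution $\mu_N$, or
\item
$X_{i,N} = U_{i,N} D_N U_{i,N}^\ast$, where $D_N$ is a deterministic Hermitian matrix of size $n_N \rightarrow \infty$ with eigenvalue distribution $\mu_N$, and the $U_{i,N}$ are independent Haar unitary matrices.
\end{enumerate}
Then $S_N(t) \rightarrow X^p(t)$ and $\Pi_N(t) \rightarrow \mc{E}^p(t)$ in $\ast$-distribution, for operators whose $\ast$-distributions depend only on the process, $p$, and $t$. Each of these limits, unless it is a scalar, has a Brown measure, and then
\[
\beta_{S_N(t)} \rightarrow \beta_{X^p(t)}, \quad \text{respectively} \quad \beta_{\Pi_N(t)} \rightarrow \beta_{\mc{E}^p(t)},
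\]
weakly. In case (2), all limits are in probability.
\end{Thm}

No relation between $N$ and $n_N$ is imposed beyond the attraction of $\mu_N$. In continuous time we obtain the following.

\begin{Cor}
\label{Cor:Matrix-Levy}
Let $\set{Y_n(t) : t \geqslant 0}$ be an additive or a multiplicative L\'evy process in $M_n(\mf{C})$, whose distribution is invariant under unitary conjugation. If $Y_n(t/2)$ converges in $\ast$-distribution, in probability, to a non-scalar operator, then $Y_n(t)$ has a limit in the same sense, and its empirical eigenvalue distribution converges weakly in probability to the Brown measure of this limit.
\end{Cor}

Under stronger assumptions on the matrices, the method applies to all polynomials.

\begin{Thm}
\label{Thm:Polynomial}
Let $x_1, \ldots, x_r$ be bounded $\ast$-free operators with no eigenvalues. For each $j$, let $Z_{j,n}$ be $n \times n$ matrices, possibly random, which converge to $x_j$ in $\ast$-distribution, in probability. Suppose that $\mf{P}(\norm{Z_{j,n}} \leqslant K) \rightarrow 1$ for some $K$. Let $U_1, \ldots, U_r$ be Haar unitary matrices, independent of each other and of the $Z_{j,n}$. If $P$ is a non-commutative polynomial in which at least two variables occur, then the empirical eigenvalue distribution of
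\[
P(U_1 Z_{1,n} U_1^\ast, \ldots, U_r Z_{r,n} U_r^\ast)
\]
converges weakly in probability to the Brown measure of $P(x_1, \ldots, x_r)$.
\end{Thm}

\begin{Remark}
Here $P$ has complex coefficients and does not involve adjoints. For Hermitian matrices this is no restriction, and polynomials in one variable are normal. So eigenvalues converge to the Brown measure for \emph{every} polynomial in independent, bounded, unitarily invariant Hermitian matrices with non-atomic limiting distributions. We do not treat general polynomials when the limits have atoms or are unbounded.
\end{Remark}

\subsection*{Prior results}

Limit theorems for sums of free self-adjoint variables, and for products of positive or of unitary ones, can be found in \cite{BP,BW}. Joint convergence of higher variations was obtained in \cite{AW} for arrays with finite moments, and for increments of free compound Poisson processes. Brown measures of freely infinitely divisible $R$-diagonal operators are studied in \cite{KPZ}.

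\'Sniady \cite{Sniady} showed that the discontinuity of the Brown measure is removed by a small Ginibre perturbation. For matrices invariant under separate left and right unitary multiplication, convergence of eigenvalues is the single ring theorem of Guionnet, Krishnapur and Zeitouni \cite{GKZ}, with the least singular value estimate supplied by Rudelson and Vershynin \cite{RV}; see also \cite{BD}, and \cite{HZ} for additive deformations. Multiplicative random walks built from such matrices are treated in \cite{Lima}. Biane's conjecture on the eigenvalues of the Brownian motion on $GL_n(\mf{C})$, which is an instance of Corollary~\ref{Cor:Matrix-Levy}, was proved in \cite{BCKP}. Quadratic polynomials in Ginibre matrices were treated in \cite{CGH}. Very recently, Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} obtained the result for arbitrary polynomials in GUE matrices, which is a case of Theorem~\ref{Thm:Polynomial}, and Han \cite{Han} for matrices with non-Gaussian entries. These models all have independent entries, a Gaussian structure, or two-sided invariance. In our setting only invariance under conjugation is available, and to our knowledge Theorem~\ref{Thm:Matrix} is new even when $A_n$ and $i B_n$ are bounded and Hermitian.

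Like the articles above, we follow Girko in reducing the problem to small singular values. In the free case we control them by a commutator of finite rank, as was done for regularity questions in \cite{CS}; see also \cite{MSW}. The derivation involved is Voiculescu's liberation derivation \cite{Voi99}. For matrices we use in addition a principle from numerical analysis, due to Demmel \cite{Dem87,Dem88}: a gradient inequality forces a badly conditioned point to lie near an algebraic hypersurface, and this is unlikely. What makes the two arguments work together is that both need the same non-degeneracy condition. For sums and products, this condition comes down to the angle between two free projections.

Section~\ref{Sec:Background} collects the background. The key estimates on small singular values are in Section~\ref{Sec:Small}. They are applied to sums and products in Section~\ref{Sec:Sums}, to triangular arrays in Section~\ref{Sec:Arrays}, and to polynomials in Section~\ref{Sec:Polynomials}. The appendix contains two algebraic lemmas needed in that last section.

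\section{Background and the Brown measure}
\label{Sec:Background}

\subsection{Affiliated operators}

Throughout, $\tau$ is a faithful normal tracial state, and $\mu_y$ is the distribution of a self-adjoint operator $y$. Different terms of a sequence may be affiliated to different algebras. Matrices are considered with the normalized trace, and their size $n$ may run along any sequence tending to infinity. The trace $\Tr$ and the Hilbert--Schmidt norm $\norm{\cdot}_{\HS}$ are not normalized.

The \emph{rank} of an affiliated operator is the trace of its range projection. It is subadditive, is preserved by adjoints, and does not increase under multiplication. Call two tuples \emph{$\eps$-close} if each coordinate of their difference is the sum of an operator of norm at most $\eps$ and an operator of rank at most $\eps$. A sequence of tuples is \emph{tight} if for each $\eps > 0$ it can be made uniformly bounded by changes of rank at most $\eps$. A sequence converging in $\ast$-distribution is tight.

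Self-adjoint perturbations of small norm or small rank change the distribution little in the L\'evy metric \cite{BV}. The properties of the rank therefore give the following.

\begin{itemize}
\item[(A)]
Let $(x_n)$ be tight and $Q$ a self-adjoint $\ast$-polynomial. If $x_n'$ is $\eps$-close to $x_n$, the L\'evy distance between $\mu_{Q(x_n)}$ and $\mu_{Q(x_n')}$ is bounded by a quantity which is independent of $n$ and tends to $0$ with $\eps$.
\end{itemize}

For uniformly bounded tuples, convergence in $\ast$-distribution is the same as convergence of $\ast$-moments. For random matrices, convergence in $\ast$-distribution \emph{in probability} means that each $\mu_{Q(x_n)}$ converges weakly in probability. By considering $Q$ with rational coefficients, we see that every subsequence then has a further subsequence which converges in $\ast$-distribution almost surely. So by conditioning, \emph{it suffices to prove Theorems~\ref{Thm:Matrix} and \ref{Thm:Polynomial} for deterministic $A_n$, $B_n$, $Z_{j,n}$, with $\norm{Z_{j,n}} \leqslant K$.}

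\begin{Lemma}
\label{Lemma:Distribution}
\
\begin{enumerate}
\item
If $x_n \rightarrow x$ in $\ast$-distribution, $Q$ is a self-adjoint $\ast$-polynomial and $f$ is continuous, then $(x_n, f(Q(x_n))) \rightarrow (x, f(Q(x)))$ in $\ast$-distribution.
\item
Let $x_n \rightarrow x$ and $y_n \rightarrow y$ in $\ast$-distribution, where $x$ is $\ast$-free from $y$. If $x_n$ is $\ast$-free from $y_n$, then $(x_n, y_n) \rightarrow (x, y)$. If $x_n, y_n$ are deterministic $n \times n$ matrices and $U_n$ is Haar unitary, then $(x_n, U_n y_n U_n^\ast) \rightarrow (x, y)$ in probability.
\item
A tight sequence has a subsequence which converges in $\ast$-distribution.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), approximate $f$ by a polynomial on an interval which carries most of the mass of $\mu_{Q(x)}$ and of every $\mu_{Q(x_n)}$, and use (A).

For (2), apply the function $\max(-K, \min(\cdot, K))$ to all real and imaginary parts. By (1), each truncated tuple converges in moments. The mixed moments converge by freeness, or by Voiculescu's asymptotic freeness theorem \cite{VDN,NS}. Now let $K \rightarrow \infty$ and use (A).

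For (3), we may assume that the tuples are self-adjoint. Along a subsequence, $\arctan x_n$ converges in moments to a bounded tuple $w$, obtained from the GNS construction. By tightness, the distributions of its coordinates have no mass at $\pm \pi/2$. Applying (1) to truncations of the tangent, and then (A), we get $x_n \rightarrow \tan w$.
\end{proof}

\subsection{Reduction to small singular values}

For $0 < \eps \leqslant 1$, denote
\[
I_\eps(y) = \tau \left[ \log^+ \frac{\eps}{\abs{y}} \right] = \int_0^\eps \mu_{\abs{y}}([0, \eta]) \,\frac{d\eta}{\eta}.
\]
We call a sequence $(y_n)$ of operators or random matrices \emph{uniformly non-singular} if
\[
\lim_{\eps \rightarrow 0} \limsup_{n \rightarrow \infty} \mf{P}\bigl(I_\eps(y_n) > \alpha\bigr) = 0 \quad \text{for all } \alpha > 0.
\]
For operators this just means that $\lim_\eps \limsup_n I_\eps(y_n) = 0$. Note that
\begin{equation}
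\label{Eq:Split}
h_y(z) = \int_0^1 \log \frac{\max(\eps, s_t(y - z))}{1 + s_t(y)} \,dt - I_\eps(y - z).
\end{equation}
Since $\abs{s_t(y - z) - s_t(y)} \leqslant \abs{z}$ (see \cite{FK} for this and other properties of $s_t$), the integrand in \eqref{Eq:Split} lies between $\log \frac{\eps}{2 + \abs{z}}$ and $\log(1 + \abs{z})$.

\begin{Lemma}
\label{Lemma:Girko}
Let $y_n$ be operators which have Brown measures, or random matrices. Suppose that $y_n \rightarrow y$ in $\ast$-distribution, and that $(y_n - z)$ is uniformly non-singular for almost every $z \in \mf{C}$. Then $h_y$ is locally integrable, $\frac{1}{2\pi} \nabla^2 h_y$ is a positive measure, and $\beta_{y_n}$ converges to it vaguely. If this measure has mass one, the convergence is weak. For random matrices, all limits are in probability.
\end{Lemma}

\begin{proof}
Quantile functions of weakly convergent measures converge almost everywhere. So the first term in \eqref{Eq:Split} is continuous for convergence in $\ast$-distribution. The functional $I_\eps$ is lower semicontinuous, so the hypothesis implies that $I_\eps(y - z) \rightarrow 0$ as $\eps \rightarrow 0$. Therefore for almost every $z$, $h_y(z)$ is finite and $h_{y_n}(z) \rightarrow h_y(z)$.

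Each $h_{y_n}$ agrees almost everywhere with a subharmonic function bounded above by $\log(1 + \abs{z})$. A sequence of such functions either tends to $-\infty$ locally uniformly, or has a subsequence which converges in $L^1_{\mathrm{loc}}$ \cite[Theorem 4.1.9]{Hor}. Hence $h_{y_n} \rightarrow h_y$ in $L^1_{\mathrm{loc}}$, and it remains to take Laplacians.

In the random case, we first get $h_{y_n}(z) \rightarrow h_y(z)$ in probability for almost every $z$. By Fubini's theorem, every subsequence has a further subsequence along which, almost surely, $h_{y_n} \rightarrow h_y$ almost everywhere. The preceding paragraph applies along it.
\end{proof}

\subsection{Haar unitary matrices}

We will use the following theorem of Parraud. The rate proved in \cite{Parraud} is $n^{-2}$ up to logarithmic factors, which is more than we need.

\begin{Thm}[Theorem 1.1 in \cite{Parraud}]
\label{Thm:Parraud}
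Let $U$ be a tuple of independent $n \times n$ Haar unitary matrices, and $u$ a tuple of free Haar unitaries, free from $M_n(\mf{C})$. Let $Z$ be a tuple of deterministic $n \times n$ matrices of norm at most $K$, and $Q$ a self-adjoint $\ast$-polynomial. Then for $f \in C_c^\infty(\mf{R})$,
\[
\abs{\mf{E} \left[ \tfrac{1}{n} \Tr f(Q(U, Z)) \right] - \tau[f(Q(u, Z))]} \leqslant C n^{-3/2} \norm{f}_{C^7},
\]
where $C$ depends only on $Q$ and $K$.
\end{Thm}

\section{Small singular values}
\label{Sec:Small}

In this section $P$ is a polynomial of degree $d$, without adjoints, in non-commuting variables which are divided into $r \geqslant 2$ groups. Let $\delta$ be the linear map determined by the rule $\delta(Q_1 Q_2) = \delta Q_1 \, (1 \otimes Q_2) + (Q_1 \otimes 1) \, \delta Q_2$, with
\[
\delta x = 1 \otimes x - x \otimes 1
\]
for the variables in the first group, and $\delta x = 0$ for the others. We fix a decomposition
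\begin{equation}
\label{Eq:Decomposition}
\delta P = \sum_{k=1}^m F_k \otimes G_k + P \otimes G_0 + F_0 \otimes P,
\end{equation}
with $m \geqslant 1$. For a unit vector $\theta \in \mf{C}^m$, denote $G[\theta] = \sum_{k=1}^m \theta_k G_k$, and let
\[
R = P P^\ast + \sum_{k=1}^m F_k F_k^\ast, \qquad R_\theta = P^\ast P + G[\theta]^\ast G[\theta].
\]

\begin{Defn}
Let $0 < c \leqslant 1$. A tuple $x$ of bounded operators is \emph{$c$-regular} if $R(x) \geqslant c$, and $R_\theta(x) \geqslant c$ for all unit vectors $\theta$.
\end{Defn}

We will often omit the argument $x$. Regularity will be used in the following way. Suppose that $\phi, \psi$ are states such that $\psi(\sum_{k=1}^m F_k F_k^\ast) \geqslant c/4$, and $\phi(G[\theta]^\ast G[\theta]) \geqslant c/4$ for all $\theta$. Then
\begin{equation}
\label{Eq:Gram}
\sum_{k, l = 1}^m \psi(F_k F_l^\ast) \, \phi(G_l^\ast G_k) \geqslant (c/4)^2.
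\end{equation}
Indeed, the left-hand side is the trace of the product of two positive $m \times m$ matrices. The first has trace at least $c/4$, and the second has least eigenvalue at least $c/4$.

\subsection{Free variables}

\begin{Prop}
\label{Prop:Wegner}
Let $x$ be a bounded tuple whose first group is $\ast$-free from the rest. Let $0 < c \leqslant 1$ and $\eps \geqslant 0$, and suppose that the distributions of $R(x)$ and of each $R_\theta(x)$ give mass at most $\eps$ to $[0, c)$. Then for all $\eta > 0$,
\[
\mu_{\abs{P(x)}}([0, \eta]) \leqslant 2 \eps + \frac{4 \sqrt{m} \, C_0}{c} \, \eta, \qquad C_0 = 2 + \norm{F_0(x)} + \norm{G_0(x)}.
\]
\end{Prop}

\begin{proof}
Let $y = P(x)$, $e = \chf{[0, \eta]}(\abs{y})$ and $f = \chf{[0, \eta]}(\abs{y^\ast})$. Then $\tau[e] = \tau[f]$, and $\norm{y e}, \norm{f y} \leqslant \eta$. We may assume that $\tau[e] > 2 \eps$ and $\eta^2 \leqslant c/4$, since otherwise the bound is trivial. Consider the states $\phi = \tau[e \,\cdot]/\tau[e]$ and $\psi = \tau[f \,\cdot]/\tau[f]$. From $R_\theta \geqslant c (1 - \chf{[0,c)}(R_\theta))$ we get $\phi(R_\theta) \geqslant c/2$, and similarly $\psi(R) \geqslant c/2$. Since $\phi(y^\ast y), \psi(y y^\ast) \leqslant c/4$, inequality \eqref{Eq:Gram} holds.

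Let $\mc{A}_1$ and $\mc{A}_2$ be the von Neumann algebras generated by the first group and by the rest, acting on the left on $L^2(\mc{A}_1 \ast \mc{A}_2)$. Let $E$ be the projection onto $\mf{C} 1$. Let $J$ be the projection onto the closed span of the alternating products of centered elements whose rightmost factor is in $\mc{A}_1$. The range of $J$ is invariant under $\mc{A}_2$, and the range of $J + E$ is invariant under $\mc{A}_1$. So $w J - J w$ is zero for $w \in \mc{A}_2$, and equals $E w - w E$ for $w \in \mc{A}_1$. By the Leibniz rule and \eqref{Eq:Decomposition},
\[
y J - J y = \sum_{k=1}^m F_k E G_k + y E G_0 + F_0 E y.
\]
Multiplying by $f$ on the left and by $e$ on the right, we see that the operator $\sum_{k=1}^m f F_k E G_k e$ has norm at most $C_0 \eta$. Its range has dimension at most $m$, so
\[
m C_0^2 \eta^2 \geqslant \Bigl\Vert \sum_{k=1}^m f F_k E G_k e \Bigr\Vert_{\HS}^2 = \sum_{k, l = 1}^m \tau[f F_k F_l^\ast] \, \tau[e G_l^\ast G_k] \geqslant \tau[e]^2 (c/4)^2. \qedhere
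\]
\end{proof}

\subsection{Random matrices}

We first show that a random real point is unlikely to be near the complex zeros of a polynomial.

\begin{Lemma}
\label{Lemma:Tube}
Let $f$ be a non-zero polynomial of degree at most $D$ on $\mf{C}^M$, and let $\xi$ be uniformly distributed in $[-1,1]^M$. The probability that $f(\xi + w) = 0$ for some $w \in \mf{C}^M$ with $\norm{w}_\infty \leqslant \eps$ is at most $5 M D \sqrt{\eps}$.
\end{Lemma}

\begin{proof}
For $0 \leqslant j \leqslant M$, let
\[
v_j(z) = \log \max \set{\abs{f(z + w)} : \abs{w_1}, \ldots, \abs{w_j} \leqslant 2 \eps, \ w_{j+1} = \ldots = w_M = 0}.
\]
Almost surely $f(\xi) \neq 0$, so all $v_j(\xi)$ are finite. Fix the coordinates of $\xi$ other than the $j$'th, and consider $v_{j-1}$ as a function of the $j$'th variable $\zeta$. It is subharmonic, and bounded above by $D \log(1 + \abs{\zeta}) + O(1)$. By the Riesz--Hadamard representation \cite[Chapter 4]{HK}, there is a positive measure $\nu$ of mass at most $D$ with
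\[
v_{j-1}(\zeta') - v_{j-1}(\zeta) = \int \log \frac{\abs{\zeta' - s}}{\abs{\zeta - s}} \,d\nu(s)
\]
whenever $v_{j-1}(\zeta)$ is finite. Therefore
\[
v_j(\xi) - v_{j-1}(\xi) \leqslant \int \log \left( 1 + \frac{2 \eps}{\abs{\xi_j - s}} \right) d\nu(s) \leqslant \sqrt{2 \eps} \int \abs{\xi_j - s}^{-1/2} \,d\nu(s).
\]
Since $\mf{E} \abs{\xi_j - s}^{-1/2} \leqslant 2$ for all $s \in \mf{C}$, the non-negative random variable $v_M(\xi) - v_0(\xi)$ has expectation at most $2 M D \sqrt{2 \eps}$.

If $f(\xi + w) = 0$ with $\norm{w}_\infty \leqslant \eps$, the function $\zeta \mapsto f(\xi + 2 \zeta w)$ on the unit disk vanishes at $1/2$. Then $v_M(\xi) - v_0(\xi) \geqslant \log 2$ by the Schwarz lemma. Now apply Markov's inequality.
\end{proof}

For the rest of the section, $Z^{(1)}, \ldots, Z^{(r)}$ are groups of deterministic $n \times n$ matrices of norm at most $K$. In the notation of Theorem~\ref{Thm:Parraud}, let
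\[
X = (U_j Z^{(j)} U_j^\ast)_{j=1}^r, \qquad x = (u_j Z^{(j)} u_j^\ast)_{j=1}^r.
\]
The groups of $x$ are $\ast$-free. Constants may depend on $K$, $c$ and \eqref{Eq:Decomposition}, but not on $n$.

\begin{Prop}
\label{Prop:Least}
The probability that $X$ is $c$-regular and the least singular value of $P(X)$ is smaller than $n^{-11}$ is $O(n^{-1/2})$.
\end{Prop}

\begin{proof}
For $g \in GL_n(\mf{C})$, let $X(g)$ be obtained from $X$ by replacing the first group with $g Z^{(1)} g^{-1}$. Let $Y(g) = P(X(g))$, and let $\sigma(g)$ be its least singular value. Denote $\rho = n^{-10}$ and $\mc{B} = \set{g : \norm{g - U_1}_{\HS} \leqslant \rho}$. Suppose that $n$ is large, $X$ is $c$-regular, and $\sigma(U_1) < n^{-11}$. Then for each $g \in \mc{B}$, the tuple $X(g)$ is $(c/2)$-regular and bounded by $2K$.

\emph{Step 1: a gradient inequality.} Let $g \in \mc{B}$ with $\sigma = \sigma(g) \leqslant \rho$. Write $Y = Y(g)$, and choose unit vectors with $Y v = \sigma u$ and $Y^\ast u = \sigma v$. For $W \in M_n(\mf{C})$, let $g_t = (1 + t W) g$. By \eqref{Eq:Decomposition}, the derivative of $Y(g_t)$ at $t = 0$ is
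\[
\dot{Y} = \sum_{k=1}^m F_k W G_k + Y W G_0 + F_0 W Y.
\]
So for $\norm{W}_{\HS} = 1$,
\[
u^\ast \dot{Y} v = \Tr(W \Gamma) + O(\rho), \qquad \Gamma = \sum_{k=1}^m G_k v u^\ast F_k.
\]
Since $X(g)$ is $(c/2)$-regular and $\sigma^2 \leqslant c/4$, inequality \eqref{Eq:Gram} holds for the vector states $\psi$, $\phi$ of $u$, $v$. Its left-hand side is $\norm{\Gamma}_{\HS}^2$. Taking for $W$ a suitable multiple of $\Gamma^\ast$, we obtain
\begin{equation}
\label{Eq:Descent}
\norm{W}_{\HS} = 1, \qquad u^\ast \dot{Y} v \in (-\infty, -c/8].
\end{equation}

\emph{Step 2: $\det Y$ is not identically zero.} Suppose that it is, and choose $g$ at which the rank of $Y$ is maximal over the interior of $\mc{B}$. Apply Step 1 with $\sigma = 0$. Write $Y(g_t)$ in the singular bases of $Y(g)$, and take the minor corresponding to the non-zero singular values $\sigma_i$ together with $u$ and $v$. This minor equals $t \, (u^\ast \dot{Y} v) \prod \sigma_i + O(t^2)$. It is non-zero for small $t > 0$, which contradicts maximality.

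\emph{Step 3: $\det Y$ has a zero in $\mc{B}$.} Suppose that it does not. Let $g$ minimize the function $\sigma(g) + \frac{c}{32} \norm{g - U_1}_{\HS}$ on $\mc{B}$. Since $\sigma(U_1) < c \rho/32$, the point $g$ is interior, and $0 < \sigma = \sigma(g) \leqslant \rho$. For $W$ as in \eqref{Eq:Descent} and $t \searrow 0$,
\[
\frac{1}{\sigma(g_t)} \geqslant \abs{v^\ast Y(g_t)^{-1} u} = \frac{1}{\sigma} - \frac{t}{\sigma^2} \, u^\ast \dot{Y} v + o(t).
\]
Thus $\sigma(g_t) \leqslant \sigma - c t/8 + o(t)$, while $\norm{g_t - g}_{\HS} \leqslant 2 t$. This contradicts minimality.

\emph{Step 4: the probability estimate.} Let $H_1, \ldots, H_{n^2}$ be an orthonormal basis of Hermitian matrices. For $\xi \in \mf{C}^{n^2}$, denote
\[
H = H(\xi) = \frac{1}{n} \sum_\alpha \xi_\alpha H_\alpha, \qquad V(\xi) = (1 + i H)(1 - i H)^{-1}.
\]
We may realize $U_1$ as $V(\xi) U_0$, where $\xi$ is uniform in $[-1,1]^{n^2}$, $U_0$ is Haar unitary, and $\xi, U_0, U_2, \ldots, U_r$ are independent. Condition on all of these except $\xi$. By Cramer's rule,
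\[
f(\xi) = \det(1 + H^2)^{d n} \det Y(V(\xi) U_0)
\]
is a polynomial of degree at most $2 d n^2$. It is non-zero unless $\det Y$ vanishes identically, a case which we may disregard by Step 2.

Let $g \in \mc{B}$, $V = V(\xi)$ and $V' = g U_0^{-1}$. We have $2 (1 + V)^{-1} = 1 - i H$ and $\norm{H} \leqslant 1$. So $\norm{(1 + V)^{-1}} \leqslant 1$ and $\norm{(1 + V')^{-1}} \leqslant 2$. Define $\xi' \in \mf{C}^{n^2}$ by $2 (1 + V')^{-1} = 1 - i H(\xi')$. Then $g = V(\xi') U_0$, and the resolvent identity gives $\norm{\xi' - \xi}_\infty \leqslant 4 n \rho$. By Step 3, $f$ therefore has a zero within this distance of $\xi$. By Lemma~\ref{Lemma:Tube}, the probability of that is at most $10 d n^4 \sqrt{4 n \rho} = 20 d n^{-1/2}$.
\end{proof}

\begin{Prop}
\label{Prop:Nonsingular}
Suppose that for some $c > 0$, either
\begin{enumerate}
\item
$x$ is $c$-regular for all large $n$, or
\item
$X$ is $c$-regular with probability $1 - O(n^{-1/2})$.
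\end{enumerate}
Then the sequence $P(X)$ is uniformly non-singular.
\end{Prop}

\begin{proof}
Choose $f \in C_c^\infty(\mf{R})$ with $0 \leqslant f \leqslant 1$, equal to $1$ on $[0, c/2]$ and to $0$ on $[c, \infty)$. We apply Theorem~\ref{Thm:Parraud} to $f(R)$ and $f(R_\theta)$. The constant is uniform in $\theta$, since the $\theta_k I_n$ can be included among the deterministic matrices.

Under (1), the expected number of eigenvalues of $R(X)$, or of a given $R_\theta(X)$, in $[0, c/2]$ is $O(n^{-1/2})$. Using a sufficiently fine finite net of vectors $\theta$, independent of $n$, we obtain (2) with $c/4$ in place of $c$.

So assume (2). Now the same comparison shows that the distributions of $R(x)$ and $R_\theta(x)$ give mass $O(n^{-1/2})$ to $[0, c/2)$. By Proposition~\ref{Prop:Wegner},
\[
\mu_{\abs{P(x)}}([0, \eta]) \leqslant C (n^{-1/2} + \eta).
\]
Next apply Theorem~\ref{Thm:Parraud} to $\chi(P^\ast P/\eta^2)$, where $0 \leqslant \chi \leqslant 1$ is smooth, equal to $1$ on $[0,1]$, and supported in $[-1, 4]$. For $n^{-1/10} \leqslant \eta \leqslant 1$ we get
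\[
\mf{E} \, \mu_{\abs{P(X)}}([0, \eta]) \leqslant C' \left( n^{-1/2} + \eta + n^{-3/2} \eta^{-14} \right) \leqslant 3 C' \eta.
\]
By monotonicity, the bound $3 C' n^{-1/10}$ holds for smaller $\eta$. Let $\Omega_n$ be the event that the least singular value of $P(X)$ is at least $n^{-11}$. Then
\[
\mf{E} \left[ \chf{\Omega_n} I_\eps(P(X)) \right] \leqslant 3 C' \left( \eps + 11 n^{-1/10} \log n \right),
\]
and $\mf{P}(\Omega_n) \rightarrow 1$ by Proposition~\ref{Prop:Least}. Markov's inequality completes the proof.
\end{proof}

\section{Convergence for sums and products}
\label{Sec:Sums}

We treat the two operations together, and at the same time pass to bounded operators. For affiliated $a$ and $b$, define two rows and a column by
\begin{gather*}
\mb{a} = (1 + a a^\ast)^{-1/2} \begin{pmatrix} a & 1 \end{pmatrix}, \qquad
\tilde{\mb{b}} = (1 + b b^\ast)^{-1/2} \begin{pmatrix} 1 & -b \end{pmatrix}, \\
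\mb{b} = \begin{pmatrix} b \\ 1 \end{pmatrix} (1 + b^\ast b)^{-1/2}.
\end{gather*}
Then $\mb{a} \mb{a}^\ast = \tilde{\mb{b}} \tilde{\mb{b}}^\ast = \mb{b}^\ast \mb{b} = 1$ and $\tilde{\mb{b}} \mb{b} = 0$. Let either
\[
y = a + b, \quad T_z = \begin{pmatrix} 0 & 1 \\ 1 & -z \end{pmatrix}, \qquad \text{or} \qquad y = a b, \quad T_z = \begin{pmatrix} 1 & 0 \\ 0 & -z \end{pmatrix}.
\]
In both cases,
\[
P_z := \mb{a} T_z \mb{b} = (1 + a a^\ast)^{-1/2} (y - z) (1 + b^\ast b)^{-1/2}.
\]
Multiplication by contractions does not increase singular values, so
\begin{equation}
\label{Eq:Compare}
\mu_{\abs{y - z}}([0, \eta]) \leqslant \mu_{\abs{P_z}}([0, \eta]).
\end{equation}
We regard $P_z$ as a polynomial in the entries $\mb{b}_1, \mb{b}_2$ of $\mb{b}$ (the first group) and those of $\mb{a}$ (the second group). For \eqref{Eq:Decomposition} we take
\[
\delta P_z = \sum_{k=1}^2 (\mb{a} T_z)_k \otimes \mb{b}_k - P_z \otimes 1.
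\]

Now let $a, b$ be $\ast$-free and non-scalar. Denote by $k(w)$ the trace of the kernel projection of an operator $w$. Eigenspaces for distinct eigenvalues are independent, so $\sum_\lambda k(a - \lambda) \leqslant 1$. Since $a$ is not a scalar, it follows that $\sup_\lambda k(a - \lambda) < 1$. The same is true of $b$. So only finitely many pairs $(\lambda, \lambda')$ satisfy
\[
k(a - \lambda) + k(b - \lambda') \geqslant 1.
\]
For the sum, let $\Sigma$ consist of the corresponding numbers $\lambda + \lambda'$. For the product, let it consist of the numbers $\lambda \lambda'$ and of $0$. For $z \notin \Sigma$, let $\kappa(z) = \max(\norm{T_z}, \norm{T_z^{-1}}) \geqslant 1$.

\begin{Prop}
\label{Prop:Gap}
Let $a_n, b_n$ be as in Theorem~\ref{Thm:Free}, and let $\mc{Z}$ be a closed subset of $\mf{C}$ disjoint from $\Sigma$. There is $c_0 > 0$ such that for all large $n$ and all $z \in \mc{Z}$, the tuple $(\mb{b}, \mb{a})$ formed from $a_n, b_n$ is $c_0 \kappa(z)^{-4}$-regular for $P_z$.
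\end{Prop}

\begin{proof}
We use the superscript $(n)$ for the operators formed from $a_n, b_n$. For $z \in \mc{Z}$ and a unit vector $\xi \in \mf{C}^2$, denote $\zeta = T_z \xi / \norm{T_z \xi}$. We claim that there is $\gamma \in (0,1)$ such that for all large $n$, and all $z$ and $\xi$,
\begin{equation}
\label{Eq:Gamma}
\mu_{\abs{\mb{a}^{(n)} \zeta}}([0, \gamma]) + \mu_{\abs{\tilde{\mb{b}}^{(n)} \xi}}([0, \gamma]) \leqslant 1 - \gamma.
\end{equation}
If not, the inequality fails along a sequence on which $n \rightarrow \infty$, $\gamma \rightarrow 0$, the vectors $\xi, \zeta$ converge, and $z$ converges in $\mc{Z} \cup \set{\infty}$. We keep the same letters for the limits. By Lemma~\ref{Lemma:Distribution}(1), the two operators in \eqref{Eq:Gamma} converge in distribution to $\abs{\mb{a} \zeta}$ and $\vert \tilde{\mb{b}} \xi \vert$. So by the portmanteau theorem,
\[
k(\zeta_1 a + \zeta_2) + k(\xi_1 - \xi_2 b) = k(\mb{a} \zeta) + k(\tilde{\mb{b}} \xi) \geqslant 1.
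\]
Each term is less than $1$, so both are positive, and thus $\zeta_1 \neq 0$ and $\xi_2 \neq 0$. The form of $T_z$ now shows that $z$ is finite, and that it is the sum, respectively the product, of $\lambda = -\zeta_2/\zeta_1$ and $\lambda' = \xi_1/\xi_2$. This means that $z \in \Sigma$, a contradiction.

Fix a large $n$ and $z \in \mc{Z}$, and omit them from the notation. The first regularity condition holds because $\sum_k F_k F_k^\ast = \mb{a} T T^\ast \mb{a}^\ast \geqslant \kappa^{-2}$. For the second, suppose that $v \in L^2(\mc{A})$ is a unit vector with
\[
\norm{P v} \leqslant \eps, \qquad \norm{G[\theta] v} \leqslant \eps, \qquad \eps \leqslant 1/2.
\]
Choose $\xi$ so that $\xi, \bar{\theta}$ is an orthonormal basis of $\mf{C}^2$. Then $\mb{b} v = \xi \otimes w + \bar{\theta} \otimes w'$, where $w' = G[\theta] v$. Since $\mb{b}$ is an isometry, $\norm{w} > 2/3$. From $\tilde{\mb{b}} \mb{b} v = 0$ and $\mb{a} T \mb{b} v = P v$ we get
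\[
\Vert (\tilde{\mb{b}} \xi) w \Vert \leqslant \eps, \qquad \norm{(\mb{a} \zeta) w} \leqslant \kappa (1 + \kappa) \eps \leqslant 2 \kappa^2 \eps.
\]
So the projections $e = \chf{[0, \gamma]}(\abs{\mb{a} \zeta})$ and $f = \chf{[0, \gamma]}(\vert \tilde{\mb{b}} \xi \vert)$ satisfy
\[
\norm{w - e f w} \leqslant \norm{(1 - e) w} + \norm{(1 - f) w} \leqslant 3 \kappa^2 \eps/\gamma.
\]
On the other hand, these projections are free, and by \eqref{Eq:Gamma} their traces $\alpha, \alpha'$ satisfy $\alpha + \alpha' \leqslant 1 - \gamma$. The known distribution of the product of two free projections \cite[Section 3.6]{VDN} gives
\[
\norm{e f}^2 \leqslant \left( \sqrt{\alpha (1 - \alpha')} + \sqrt{\alpha' (1 - \alpha)} \right)^2 \leqslant 1 - (1 - \alpha - \alpha')^2 \leqslant 1 - \gamma^2.
\]
Hence $\norm{w - e f w} \geqslant \gamma^2 \norm{w}/2 > \gamma^2/3$, and so $\eps > \gamma^3/(9 \kappa^2)$. We may take $c_0 = \gamma^6/81$.
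\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Free}]
Let $y_n$ be $a_n + b_n$, respectively $a_n b_n$. Combine Proposition~\ref{Prop:Gap}, Proposition~\ref{Prop:Wegner} with $\eps = 0$, and \eqref{Eq:Compare}. For large $n$ this gives
\begin{equation}
\label{Eq:Wegner}
\mu_{\abs{y_n - z}}([0, \eta]) \leqslant C \kappa(z)^4 \eta, \qquad z \in \mc{Z}, \ \eta > 0.
\end{equation}
So $(y_n - z)$ is uniformly non-singular for each $z \notin \Sigma$. By Lemma~\ref{Lemma:Distribution}(2), $y_n \rightarrow y$ in $\ast$-distribution.

We apply this first to the bounded operators $a_n = a \chf{[0,n]}(\abs{a})$, $b_n = b \chf{[0,n]}(\abs{b})$. Lemma~\ref{Lemma:Girko} shows that $h_y$ agrees almost everywhere with a subharmonic function. By Jensen's formula, $\frac{1}{2\pi} \nabla^2 h_y$ has mass one provided that $h_y(z)/\log \abs{z} \rightarrow 1$ as $z \rightarrow \infty$. We already know that $h_y(z) \leqslant \log(1 + \abs{z})$.

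For the lower bound, fix $\alpha \in (0, 1/2)$, and write $y$ as the sum of a bounded operator, of norm $L$ say, and an operator of rank at most $\alpha$. Let $\abs{z} > L + 1$. For $\alpha < t < 1 - \alpha$ we have $s_t(y) \leqslant L$ and $s_t(y - z) \geqslant \abs{z} - L$. So the first term in \eqref{Eq:Split}, with $\eps = 1$, is at least
\[
(1 - 2 \alpha) \log \frac{\abs{z} - L}{1 + L} - 2 \alpha \log(2 + \abs{z}).
\]
Also $\mu_{\abs{y - z}}([0,1]) \leqslant \alpha$. Apply \eqref{Eq:Wegner} to the constant sequences $a_n = a$, $b_n = b$, with $\mc{Z}$ the complement of a large open disk, on which $\kappa(z) = O(\abs{z})$. We get
\[
I_1(y - z) \leqslant \int_0^1 \min \bigl( \alpha, C' \abs{z}^4 \eta \bigr) \,\frac{d\eta}{\eta} \leqslant 4 \alpha \log \abs{z} + O(1).
\]
Thus $\liminf_{z \rightarrow \infty} h_y(z)/\log \abs{z} \geqslant 1 - 8 \alpha$. Since $\alpha$ is arbitrary, $y$ has a Brown measure.

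Finally, take general $a_n, b_n$. A limit of scalars is a scalar, so for large $n$ these operators are not scalars. By what we just proved, $y_n$ has a Brown measure. A second application of Lemma~\ref{Lemma:Girko} gives $\beta_{y_n} \rightarrow \beta_y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Matrix}]
We may take $A_n, B_n$ deterministic. The distribution of the eigenvalues does not change if we use the pair $U_2 A_n U_2^\ast$, $U_1 B_n U_1^\ast$ with two independent Haar unitaries. Let $Y_n$ be the sum or the product of this pair. By Lemma~\ref{Lemma:Distribution}(2), $Y_n \rightarrow y$ in $\ast$-distribution, in probability.

Let $Z^{(1)}$ and $Z^{(2)}$ consist of the entries of $\mb{b}$ and $\mb{a}$ formed from $B_n$ and $A_n$. These matrices are contractions. The free tuple $x$ of Section~\ref{Sec:Small} is then the one formed from $a_n = u_2 A_n u_2^\ast$ and $b_n = u_1 B_n u_1^\ast$. For $z \notin \Sigma$, Proposition~\ref{Prop:Gap} verifies condition (1) of Proposition~\ref{Prop:Nonsingular}. So $P_z(X)$ is uniformly non-singular, and by \eqref{Eq:Compare} so is $Y_n - z$. Since $y$ has a Brown measure by Theorem~\ref{Thm:Free}, Lemma~\ref{Lemma:Girko} finishes the proof.
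\end{proof}

\section{Convergence for triangular arrays}
\label{Sec:Arrays}

We first establish convergence in $\ast$-distribution.

\begin{Prop}
\label{Prop:Array}
In the setting of Theorem~\ref{Thm:Levy}, let $k_N/N \rightarrow t$. Then the pair
\[
y_N = \Bigl( \sum_{i=1}^{k_N} p(X_{i,N}), \ \prod_{i=1}^{k_N} \bigl(1 + p(X_{i,N})\bigr) \Bigr)
\]
converges in $\ast$-distribution (in probability in case (2)). The limit is the same in both cases, and depends only on the process, $p$ and $t$.
\end{Prop}

\begin{proof}
By the theorem of Bercovici and Pata \cite{BP}, the finite measures $N \frac{x^2}{1 + x^2} \,d\mu_N$ converge weakly and the numbers $N \int \frac{x}{1 + x^2} \,d\mu_N$ converge, to limits determined by the process. It follows that
\begin{equation}
\label{Eq:Generator}
\lim_{N \rightarrow \infty} N \int f \,d\mu_N
\end{equation}
exists, and is determined by the process, for each bounded continuous $f$ with an expansion $f(x) = b x + c x^2 + o(x^2)$ at zero. Such functions form a $\ast$-algebra.

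Suppose first that $p$ is bounded. Fix $d$. For a bounded tuple $y$, let $m(y)$ be the vector of all products of its $\ast$-moments of total degree at most $d$, including the empty product. For a pair $y = (S, \Pi)$, let $y \circ v = (S + v, \Pi (1 + v))$. If $v$ is $\ast$-free from $y$, the formula for mixed moments of free variables gives
\[
m(y \circ v) = \Phi(m(v)) \, m(y),
\]
where $\Phi$ is a fixed linear map with matrix values. Since $y \circ 0 = y$, we can rewrite this as
\[
m(y \circ v) = \bigl( I + \Phi(m(v) - m(0)) \bigr) \, m(y).
\]
For $v = p(X_{i,N})$, by \eqref{Eq:Generator} the vector $N (m(v) - m(0))$ has a limit $\ell$. Iterating, in case (1) we get
\begin{equation}
\label{Eq:Moments}
m(y_N) \rightarrow e^{t \Phi(\ell)} \, m((0, 1)).
\end{equation}
For $n \times n$ matrices, the Weingarten formula \cite{CSn} gives $\mf{E} \, m(y \circ U v U^\ast) = \Phi_n(m(v)) \, m(y)$, with linear maps $\Phi_n \rightarrow \Phi$. So in case (2) the same iteration shows that $\mf{E} \, m(y_N)$ has the limit in \eqref{Eq:Moments}. Since $d$ is arbitrary and $m$ includes products of moments, the $\ast$-moments of $y_N$ converge in probability.

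Next we check that in case (1), the pairs $y_N$ are uniformly bounded. Then the limiting moments are those of a bounded pair, and in both cases convergence of moments implies convergence in $\ast$-distribution. For the sum, apply to the real and imaginary parts Voiculescu's inequality \cite{Voi86}
\[
\Bigl\Vert \sum w_i \Bigr\Vert \leqslant \max \norm{w_i} + 2 \Bigl( \sum \tau[w_i^2] \Bigr)^{1/2},
\]
valid for free centered self-adjoint $w_i$, and use \eqref{Eq:Generator}. For the product $\Pi$, the distribution of $\Pi^\ast \Pi$ is $\nu_N^{\boxtimes k_N}$, where $\nu_N$ is the distribution of $\abs{1 + p(X_{1,N})}^2$. The measures $\nu_N$ have uniformly bounded supports, and $\int (s - 1) \,d\nu_N$ and $\int (s - 1)^2 \,d\nu_N$ are $O(1/N)$. So on a fixed disk around zero,
\[
\int \frac{z s}{1 - z s} \,d\nu_N(s) = \frac{z}{1 - z} + O(\abs{z}/N).
\]
Inverting this function, we see that the $S$-transform $\mc{S}_N$ of $\nu_N$ is $1 + O(1/N)$ on a smaller fixed disk. Thus $\mc{S}_N^{-k_N}$ is uniformly bounded there. By Lagrange inversion, $j \, \tau[(\Pi^\ast \Pi)^j]$ is the coefficient of $z^{j-1}$ in $\bigl((1 + z) \mc{S}_N(z)^{-k_N}\bigr)^j$. By Cauchy's estimate it is at most $C^j$, and so $\norm{\Pi}^2 \leqslant C$.

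For general $p$, let $p_L$ be a bounded admissible function equal to $p$ on $[-L, L]$. Replacing $p$ by $p_L$ changes each coordinate of $y_N$ by an operator of rank at most $k_N \, \mu_N(\abs{x} > L)$. This tends to zero as $L \rightarrow \infty$, uniformly in $N$. So in case (1) the sequence $y_N$ is tight, and by (A) each sequence $\mu_{Q(y_N)}$ is Cauchy in the L\'evy metric. Lemma~\ref{Lemma:Distribution}(3) provides a limiting pair. Its $\ast$-distribution is the limit of those obtained for $p_L$. The same rank bound and (A) give convergence to it in case (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Levy}]
Proposition~\ref{Prop:Array} defines $X^p(t)$ and $\mc{E}^p(t)$. Write $\Pi_N(t) = \Pi_N' \Pi_N''$, where $\Pi_N' = \Pi_N(t/2)$. By the same proposition, both factors converge to $\mc{E}^p(t/2)$. In case (1) they are $\ast$-free. In case (2) they are independent, and the distribution of $\Pi_N''$ is unchanged by conjugation with an independent Haar unitary. By Lemma~\ref{Lemma:Distribution}(2), $\mc{E}^p(t)$ has the $\ast$-distribution of the product of two $\ast$-free copies of $\mc{E}^p(t/2)$. If it is not a scalar, then neither are these copies, and Theorem~\ref{Thm:Free} or Theorem~\ref{Thm:Matrix} applies. The argument for sums is identical.
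\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Matrix-Levy}]
$Y_n(t)$ is the sum or the product of two independent copies of $Y_n(t/2)$, and the second copy may be conjugated by an independent Haar unitary. Apply Lemma~\ref{Lemma:Distribution}(2) and Theorem~\ref{Thm:Matrix}.
\end{proof}

\section{Convergence for polynomials}
\label{Sec:Polynomials}

We work in the setting of Theorem~\ref{Thm:Polynomial}, with deterministic $Z_j = Z_{j,n}$ of norm at most $K$, and $X_j = U_j Z_j U_j^\ast$. Each variable forms its own group. Let $\mc{P}_d$ be the space of polynomials of degree at most $d$ in $\mf{C} \langle t_1, \ldots, t_r \rangle$. A non-constant polynomial is \emph{irreducible} if it is not a product of two non-constant ones. The following statement takes the place of Proposition~\ref{Prop:Gap}.

\begin{Prop}
\label{Prop:Two-relations}
Let $P$ be irreducible of degree $d$, and let $\mc{K}$ be a compact subset of $\mc{P}_d \setminus \mf{C} P$. There is $c > 0$ such that with probability $1 - O(e^{-n})$,
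\[
P(X)^\ast P(X) + Q(X)^\ast Q(X) \geqslant c \quad \text{for all } Q \in \mc{K}.
\]
\end{Prop}

\begin{proof}
A unit vector $v \in \mf{C}^n$ defines a form $\Gamma_v(Q, Q') = \langle Q(X) v, Q'(X) v \rangle$ on $\mc{P}_d$. It belongs to the compact set $\mc{G}$ of positive semidefinite forms $\Gamma$ such that
\[
\Gamma(1,1) = 1, \qquad \Gamma(t_j Q, t_j Q) \leqslant K^2 \,\Gamma(Q, Q) \quad \text{for } Q \in \mc{P}_{d-1}.
\]
Let $\mc{G}_0 \subseteq \mc{G}$ be the closed set of forms whose null space contains both $P$ and an element of $\mc{K}$. It suffices to show that each $\Gamma \in \mc{G}_0$ has an open neighborhood which, with probability $1 - O(e^{-n})$, contains no $\Gamma_v$. Indeed, finitely many of these neighborhoods cover $\mc{G}_0$. On the complement of their union, $\Gamma(P,P) + \Gamma(Q,Q)$ has a positive lower bound for $Q \in \mc{K}$, by compactness.

Fix $\Gamma \in \mc{G}_0$, with null space $\mc{N}$. Let $V$ be the Hilbert space $\mc{P}_d/\mc{N}$, and $V_0 \subseteq V$ the image of $\mc{P}_{d-1}$. Denote their dimensions by $l$ and $l_0$. Left multiplication by $t_j$ induces a map $L_j : V_0 \rightarrow V$ of norm at most $K$. By Lemma~\ref{Lemma:Count},
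\begin{equation}
\label{Eq:Count}
l \leqslant r l_0 - 1.
\end{equation}
For a linear map $W : V \rightarrow \mf{C}^n$, denote $\Lambda_j(W) = Z_j W|_{V_0} - W L_j$. Then $\Lambda_j$ has norm at most $2K$ with respect to the Hilbert--Schmidt norms.

Choose a linear section $s : V \rightarrow \mc{P}_d$ with $s(V_0) \subseteq \mc{P}_{d-1}$, and let $W_v \xi = s(\xi)(X) v$. Both $W_v^\ast W_v$ and $\norm{X_j W_v|_{V_0} - W_v L_j}_{\HS}^2$ are fixed linear functions of $\Gamma_v$. At $\Gamma$, these functions take the values $I$ and $0$. Let $0 < \eps < 1$. Passing to the polar part of $W_v$, we find a neighborhood of $\Gamma$, independent of $n$, with the following property. If it contains some $\Gamma_v$, then there is an isometry $W : V \rightarrow \mf{C}^n$ such that
\begin{equation}
\label{Eq:Intertwiner}
\norm{\Lambda_j(U_j^\ast W)}_{\HS} \leqslant \eps, \qquad j = 1, \ldots, r.
\end{equation}
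It remains to bound the probability of this event. Below, the constants $C_i$ do not depend on $\eps$ or $n$, and $n$ is large depending on $\eps$.

Let $\pi$ be the orthogonal projection of $V$ onto $V_0$. On the maps which vanish on $V_0^\perp$, $\Lambda_j$ acts as $Z_j \otimes 1 - 1 \otimes (\pi L_j)^T$. This $n l_0 \times n l_0$ matrix converges in $\ast$-moments to $x_j \otimes 1 - 1 \otimes (\pi L_j)^T$. The limit is injective, as we see by putting $\pi L_j$ in triangular form, because $x_j$ has no eigenvalues. So there is $\sigma > 0$ such that for large $n$, each $\Lambda_j$ has at least
\[
k = \left\lceil n \left( l_0 - \tfrac{1}{2r} \right) \right\rceil \geqslant n/2
\]
singular values which are at least $\sigma$. Let $\Xi$ be an $n \times l$ matrix with independent complex Gaussian entries of variance $1/n$. Bounding the Gaussian density on $\mf{C}^k$ by its maximum, for $\eta > 0$ we get
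\[
\mf{P}\bigl( \norm{\Lambda_j(\Xi)}_{\HS} \leqslant \eta \bigr) \leqslant \frac{(n \eta^2/\sigma^2)^k}{k!} \leqslant (C_1 \eta)^{2k}.
\]
In the polar decomposition $\Xi = W' \abs{\Xi}$, the isometry $W'$ is uniformly distributed and independent of $\abs{\Xi}$, and $\abs{\Xi} \rightarrow I_l$ in probability. So for large $n$, given $W'$, we have $\norm{\Xi - W'}_{\HS} \leqslant \eps$ with probability at least $1/2$. Therefore
\[
\mf{P}\bigl( \norm{\Lambda_j(W')}_{\HS} \leqslant (1 + 2K) \eps \bigr) \leqslant 2 (C_2 \eps)^{2k}.
\]

The set of isometries $V \rightarrow \mf{C}^n$ contains an $\eps$-net with at most $(3 \sqrt{l}/\eps)^{2 n l}$ elements. If \eqref{Eq:Intertwiner} holds for some $W$, it holds for an element of the net with $(1 + 2K) \eps$ in place of $\eps$. For a fixed $W$, the isometries $U_j^\ast W$ are independent and uniformly distributed. So the probability in question is at most
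\[
(3 \sqrt{l}/\eps)^{2 n l} \, 2^r (C_2 \eps)^{2 r k} \leqslant (C_3 \eps)^n,
\]
since $2 r k - 2 n l \geqslant n$ by \eqref{Eq:Count}. Finally, choose $\eps$ so that $C_3 \eps \leqslant e^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Polynomial}]
Write $P = g(\tilde{P})$, where $g$ is a polynomial in one variable and the degree of $\tilde{P}$ is as small as possible. At least two variables occur in $\tilde{P}$. For bounded $y$, $\beta_{g(y)}$ is the image of $\beta_y$ under $g$ \cite{Brown}. So we may assume that $P$ is not of the form $g(\tilde{P})$ with $\deg g \geqslant 2$. For such $P$, the free Bertini theorem of Vol\v{c}i\v{c} \cite{Volcic} states that $P_z = P - z$ is irreducible for all but finitely many $z \in \mf{C}$.

Fix such a $z$, let $d = \deg P$, and number the variables so that $t_1$ occurs in $P$. By Lemma~\ref{Lemma:Derivation}, $P_z$ has a decomposition \eqref{Eq:Decomposition} in which $F_1$ and all $G[\theta]$ lie in $\mc{P}_d \setminus \mf{C} P_z$. Proposition~\ref{Prop:Two-relations} with $\mc{K} = \set{G[\theta] : \norm{\theta} = 1}$ gives a lower bound for all $R_\theta(X)$.

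For $R(X)$, we apply the same proposition to the matrices $X_j^\ast$, and to the polynomials obtained from $P_z$ and $F_1$ by reversing words and conjugating coefficients. This operation preserves irreducibility, and $x_j^\ast$ has no eigenvalues because $k(w^\ast) = k(w)$ in a finite von Neumann algebra. We get a lower bound for $P_z P_z^\ast + F_1 F_1^\ast \leqslant R$.

Thus condition (2) of Proposition~\ref{Prop:Nonsingular} holds, and $P(X) - z$ is uniformly non-singular. By asymptotic freeness, $P(X) \rightarrow P(x_1, \ldots, x_r)$ in $\ast$-distribution, in probability. Now apply Lemma~\ref{Lemma:Girko}.
\end{proof}

\appendix

\section{Two lemmas on polynomials in non-commuting variables}

We keep the notation of Section~\ref{Sec:Polynomials}. The first lemma is a truncated form of Lewin's Schreier formula for free algebras \cite{Lewin}.

\begin{Lemma}
\label{Lemma:Count}
Let $\mc{N} \subseteq \mc{P}_d$ be a subspace, and $\mc{N}_0 = \mc{N} \cap \mc{P}_{d-1}$. Suppose that $1 \notin \mc{N}$, that $t_j \mc{N}_0 \subseteq \mc{N}$ for all $j$, and that $\mc{N}$ strictly contains $\mf{C} P$ for an irreducible $P$ of degree $d$. Then
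\[
\dim (\mc{P}_d/\mc{N}) \leqslant r \dim (\mc{P}_{d-1}/\mc{N}_0) - 1.
\]
\end{Lemma}

\begin{proof}
Let $\mc{N}' = \bigoplus_j t_j \mc{N}_0 \subseteq \mc{N}$. Since $\mc{P}_d = \mf{C} \oplus \bigoplus_j t_j \mc{P}_{d-1}$,
\[
\dim (\mc{P}_d/\mc{N}) = 1 + r \dim (\mc{P}_{d-1}/\mc{N}_0) - \dim (\mc{N}/\mc{N}').
\]
So we need to show that $\dim (\mc{N}/\mc{N}') \geqslant 2$. Let $Q_0$ be a non-zero element of $\mc{N}$ of least degree. It is not constant, and it is not in $\mc{N}'$.

Suppose that $\dim (\mc{N}/\mc{N}') = 1$. Then each non-zero $Q \in \mc{N}$ has the form $\lambda Q_0 + \sum_j t_j Q_j$, with $Q_j \in \mc{N}_0$ and $\deg Q_j < \deg Q$. By induction on the degree, every element of $\mc{N}$ is a left multiple of $Q_0$. Since $P$ is irreducible, $Q_0 \in \mf{C} P$. Comparing degrees, we get $\mc{N} = \mf{C} P$, a contradiction.
\end{proof}

\begin{Lemma}
\label{Lemma:Derivation}
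Let $P$ have degree $d$, and suppose that $t_1$ and at least one other variable occur in it. Let $\delta$ be the derivation for the group $\set{t_1}$. Then there is a decomposition \eqref{Eq:Decomposition}, with $m \geqslant 1$, in which each of the families $F_1, \ldots, F_m$ and $G_1, \ldots, G_m$ lies in $\mc{P}_d$ and is linearly independent modulo $\mf{C} P$.
\end{Lemma}

\begin{proof}
For a monomial $w$,
\begin{equation}
\label{Eq:Monomial}
\delta w = \sum_{w = w' w''} \bigl( \chf{\{w'' \text{ begins with } t_1\}} - \chf{\{w' \text{ ends with } t_1\}} \bigr) \, w' \otimes w''.
\end{equation}
Different monomials contribute different tensors, and $\delta P$ has total degree at most $d$. Fix a monomial $w_0$ of degree $d$ which occurs in $P$, and let $\mc{W}$ be the span of the other monomials in $\mc{P}_d$. Then $\mc{P}_d = \mf{C} P \oplus \mc{W}$, so
\[
\delta P = \omega + P \otimes G_0 + F_0 \otimes P, \qquad \omega \in \mc{W} \otimes \mc{W}, \quad F_0 \in \mc{W}, \quad G_0 \in \mc{P}_d.
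\]
If $\omega \neq 0$, a shortest representation of $\omega$ as a sum of simple tensors has the required properties.

Suppose that $\omega = 0$. Taking the coefficient of $w_0$ in the first tensor factor, and using the bound on the total degree, we see that $G_0$ is a constant. Doing the same in the second factor, we see that $F_0$ is a constant. So $\delta P$ contains no term $w' \otimes w''$ with both words non-empty. By \eqref{Eq:Monomial}, no monomial of $P$ contains both $t_1$ and another variable. Hence $P$ contains a positive power $w_1$ of $t_1$, and a non-empty monomial $w_2$ without $t_1$. Comparing the coefficients of $1 \otimes w_1$ gives $F_0 = 1$, while comparing those of $1 \otimes w_2$ gives $F_0 = 0$. This is a contradiction.
\end{proof}

\end{document}
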